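\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarka}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{Cap}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Spherical maximal operators with arbitrary sets of dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B25, 28A80}

\begin{abstract}
For every $E\subset[1,2]$ and $d\ge2$ we determine the closure of the $L^p\to L^q$ type set of the spherical maximal operator with dilations in $E$. The new case is the plane, where the proof rests on an incidence bound for circles of two fixed radii. For radial functions in the plane we characterize boundedness at every pair $(p,q)$, endpoints included. We also disprove the fractal local smoothing conjecture, which would have implied the first result.
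\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, let $\sigma$ be normalized surface measure on $S^{d-1}$, and let $E\subset[1,2]$ be nonempty. Put
\[A_tf(x)=\int f(x-t\omega)\,d\sigma(\omega),\qquad M_Ef=\sup_{t\in E}|A_tf|.\]
The \emph{type set} $\T_E$ consists of those $(\frac1p,\frac1q)\in[0,1]^2$ for which $M_E:L^p\to L^q$ is bounded. Testing only on radial functions gives the larger set $\T_E^\rad$. Write $N(E,\delta)$ for the least number of intervals of length $\delta$ that cover $E$, and $\beta$ for the upper Minkowski dimension of $E$. Our results involve the \emph{Legendre--Assouad function} of \cite{BRS,BRRS},
\[\nu^\sharp(\alpha)=\limsup_{\delta\to0}\frac{\log\sup_{\delta\le|J|\le1}|J|^{-\alpha}N(E\cap J,\delta)}{\log(1/\delta)},\]
where $J$ runs over intervals, and the triangle
\[\Delta_\beta=\big\{(\tfrac1p,\tfrac1q):\ \tfrac1{dp}\le\tfrac1q\le\tfrac1p,\ \ \tfrac dp\le d-1+\tfrac{1-\beta}q\big\}.\]

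For $E=[1,2]$ the $L^p$ theory is due to Stein \cite{St} and Bourgain \cite{Bo86}, and $\overline{\T_E}$ was found by Schlag \cite{Sch} and Schlag--Sogge \cite{SS}. Seeger, Wainger and Wright \cite{SWW1} proved that $M_E$ is bounded on $L^p$ for $p>1+\frac\beta{d-1}$. In \cite{AHRS,RS} the set $\overline{\T_E}$ was determined for quasi-Assouad regular sets and their finite unions. Beltran, Roos and Seeger \cite{BRS} treated all sets $E$, but only radial functions (see also Zhao \cite{Zh}). They showed that $\T^\rad_E\subset\Delta_\beta$, found $\T_E^\rad$ for $d\ge3$, and proved that for $d=2$
\begin{equation}\label{eq:BRS}
\overline{\T_E^\rad}=\Delta_\beta\cap\big\{\tfrac1q\nu^\sharp(\tfrac q2-1)+\tfrac1p-\tfrac1q\le\tfrac12\big\}.
\end{equation}
Two questions remained: the analogue of \eqref{eq:BRS} for general functions, and which boundary points of \eqref{eq:BRS} belong to $\T^\rad_E$. We answer both.

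\subsubsection*{General functions} The following theorem solves the type set problem raised in \cite{BRS} and in the survey \cite[\S5]{RS2}.

\begin{thm}\label{thm:main}
Let $d\ge2$ and $E\subset[1,2]$. Then
\[\overline{\T_E}=\Delta_\beta\cap\Big\{(\tfrac1p,\tfrac1q):\ \tfrac1q\,\nu^\sharp\big(\tfrac{(d-1)q}2(1-\tfrac1p-\tfrac1q)\big)+\tfrac{d+1}2(\tfrac1p-\tfrac1q)\le\tfrac{d-1}2\Big\},\]
where the origin is understood to belong to the right-hand side.
\end{thm}

The necessity of the last condition is known \cite{AHRS,RS}. Its sufficiency for $d\ge3$, and for $d=2$, $p\le2$, can be deduced from the $L^2\to L^q$ estimates in \cite[Theorem 1.5]{BRRS}. We include the short proofs. What is new is the range $d=2$, $p>2$.

To compare with earlier work in the plane, fix $\alpha\in[0,1]$ and consider the line $1-\frac1p=\frac{1+2\alpha}q$. The theorem requires a sharp estimate at $q=3+3\alpha-\nu^\sharp(\alpha)$, which may be arbitrarily close to $2+3\alpha$. The $L^2$ method reaches $q=2+4\alpha$. Under an Assouad type hypothesis, the bilinear method of Lee, Roncal, Zhang and Zhao \cite{LRZZ} reaches $q>2+2\alpha+\frac{2\alpha}{1+2\alpha}$, and this threshold exceeds $2+3\alpha$ for $0<\alpha<\frac12$. We reach $2+3\alpha$ by combining Plancherel's theorem with a geometric inequality for two radii (Proposition \ref{prop:two}).

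Theorem \ref{thm:main} does not decide which boundary points lie in $\T_E$. That question contains the open endpoint problems of \cite[\S3]{RS2}.

\subsubsection*{Radial functions in the plane} Here we can decide every exponent. Let $E_\delta$ be the closed $\delta$-neighborhood of $E$, so that $|E_\delta|\sim\delta N(E,\delta)$. For $q>2$ put
\[\Phi_q(\delta,\rho)=\sup_{s\in\R}\int_{E_\delta}(\rho+|u-s|)^{1-\frac q2}\,du.\]
For compact $K\subset\R$ let $\capa(K)$ be the Bessel capacity, that is, the infimum of $\|\phi\|_{H^{1/2}}^2$ over real Schwartz functions with $\phi\ge1$ on $K$. Since $\T_E^\rad\subset\Delta_\beta$, only the range $p\le q\le2p$ needs to be considered.

\begin{thm}\label{thm:radial}
Let $d=2$, $E\subset[1,2]$, $1\le p<\infty$ and $p\le q\le2p$. Then $M_E:L^p_\rad\to L^q$ is bounded if and only if one of the following holds.
\begin{enumerate}[(i)]
\item $p>2$.
\item $p<2$, $\ \sup_{\delta\le1}\delta^{q(1-\frac2p)}|E_\delta|<\infty$, and, in case $q>2$, also
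\[\sup_{\delta\le1}\ \delta^{q(\frac12-\frac1p)}\,\Phi_q(\delta,\delta)<\infty.\]
\item $p=2<q$ and $\ \sup_{\delta\le\rho\le1}(\log\frac{2\rho}\delta)^{q/2}\,\Phi_q(\delta,\rho)<\infty$.
\item $p=q=2$ and $|K+\overline E|\le C\capa(K)$ for some $C$ and all compact $K\subset\R$.
\end{enumerate}
\end{thm}

Part (i) is \cite[Theorem 1.4(v)]{BRS} applied to $[1,2]$, and the case $p=q<2$ is in \cite{SWW2}. Partial endpoint results were obtained in \cite{BRS,Zh}. The capacity in (iv) cannot be replaced by the expected condition on covering numbers; see the end of \S\ref{sec:radial}.

\subsubsection*{Fractal local smoothing} Let $P_j$ be a Littlewood--Paley projection to frequencies of size $2^j$, and let $\mathcal E_j$ be any maximal $2^{-j}$-separated subset of $E$. Theorem \ref{thm:main} would follow from the $L^p\to L^q$ conjecture of Beltran, Roos, Rutar and Seeger \cite[Conjecture 1.6]{BRRS}. For $p=q>2$ that conjecture asserts
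\begin{equation}\label{eq:LS}
\sum_{t\in\mathcal E_j}\|e^{it\sqrt{-\Delta}}P_jf\|_p^p\lesssim_\eps2^{j(\nu^\sharp(\alpha)+\eps)}\|f\|_p^p,\qquad\alpha=(d-1)(\tfrac p2-1).
\end{equation}
They proved \eqref{eq:LS} for radial $f$, and noted that for $p\ge\frac{2d}{d-1}$ it follows from Sogge's local smoothing conjecture. It fails throughout the remaining range.

\begin{thm}\label{thm:counter}
Let $d\ge2$ and $2<p<\frac{2d}{d-1}$. There are $E\subset[1,2]$ and $\eps>0$ for which \eqref{eq:LS} is false.
\end{thm}

\subsubsection*{Notation} We write $A\lesssim B$ if $A\le CB$, with $C$ independent of the functions and scales involved, and $A\sim B$ if $A\lesssim B\lesssim A$. For continuous $f$ the function $M_Ef$ depends only on $\overline E$. So we assume that $E$ is compact, and restrict suprema to a countable dense subset where measurability requires it.

\subsubsection*{Structure of the paper}
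\begin{itemize}
\item \S\ref{sec:nec} contains the necessary condition in Theorem \ref{thm:main} and a reduction.
\item \S\ref{sec:two} contains the inequality for two radii.
\item In \S\ref{sec:upper} the proof of Theorem \ref{thm:main} is completed.
\item Theorems \ref{thm:radial} and \ref{thm:counter} are proved in \S\ref{sec:radial} and \S\ref{sec:counter}.
\end{itemize}

\section{Necessary conditions}\label{sec:nec}

By its definition $\nu^\sharp$ is Lipschitz, $\nu^\sharp(0)=\beta$, and
\[\max(\alpha,\beta)\le\nu^\sharp(\alpha)\le\max(\alpha,1)\quad\text{for }\alpha\ge0.\]
Let $\mathcal W$ be the right-hand side in Theorem \ref{thm:main}; it is a closed set. Its defining inequality can be rewritten as
\begin{equation}\label{eq:W}
\tfrac qp\le d+\alpha-\nu^\sharp(\alpha),\qquad\text{where }\alpha=\tfrac{(d-1)q}2(1-\tfrac1p-\tfrac1q).
\end{equation}

\begin{lemma}[cf.\ {\cite[Lemma 5.1]{RS}}]\label{lem:nec}
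$\T_E\subset\mathcal W$.
\end{lemma}

\begin{proof}
As $\T_E\subset\T_E^\rad\subset\Delta_\beta$, we only have to prove \eqref{eq:W} for $q<\infty$. Let $\delta\le|J|\le1$, $t_0\in E\cap J$ and $\kappa=(\delta/|J|)^{1/2}$. Write $y=(y_1,y')$, and let $f$ be the indicator of $\{||y|-t_0|\le C\delta,\ |y'|\le3\kappa\}$. Then $\|f\|_p^p\lesssim\delta\kappa^{d-1}$.

Suppose that $t\in E\cap J$, $|x_1-(t-t_0)|\le\delta$, $|x'|\le\delta/\kappa$, and that $\omega\in S^{d-1}$ satisfies $|\omega-e_1|\le\kappa$. The vector $v=x-(t-t_0)\omega$ has $|v|^2\lesssim\delta$ and $|v\cdot\omega|\lesssim\delta$. Hence $|x-t\omega|^2=|v-t_0\omega|^2=t_0^2+O(\delta)$, and $f(x-t\omega)=1$ if $C$ is large. So $M_Ef\gtrsim\kappa^{d-1}$ on a set of measure $\gtrsim N(E\cap J,\delta)\,\delta(\delta/\kappa)^{d-1}$. Boundedness of $M_E$ now gives $N(E\cap J,\delta)(\delta/|J|)^\alpha\delta^{d-q/p}\lesssim1$, which implies \eqref{eq:W}.
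\end{proof}

Put $Q_1=(0,0)$, $Q_2=(\frac{d-1}{d-1+\beta},\frac{d-1}{d-1+\beta})$ and, for $\alpha\ge0$,
\[Q(\alpha)=\Big(\frac{d+\alpha-\nu^\sharp(\alpha)}{q(\alpha)},\frac1{q(\alpha)}\Big),\qquad q(\alpha)=d+1+\tfrac{d+1}{d-1}\alpha-\nu^\sharp(\alpha).\]

\begin{lemma}\label{lem:hull}
$\mathcal W$ lies in the convex hull of $Q_1$, $Q_2$ and $\{Q(\alpha):0\le\alpha\le1\}$.
\end{lemma}

\begin{proof}
The part of $\Delta_\beta$ where $\alpha\le0$ is the triangle with vertices $(\frac12,\frac12)$, $Q_2$ and $Q(0)$, and $(\frac12,\frac12)\in[Q_1,Q_2]$. The points with a given $\alpha>0$ lie on the line $\frac qp=q-1-\frac{2\alpha}{d-1}$. On this line, \eqref{eq:W} and $p\le q$ amount to $2+\frac{2\alpha}{d-1}\le q\le q(\alpha)$. This is a segment from a point of $[Q_1,Q_2]$ to $Q(\alpha)$. Finally, for $\alpha\ge1$ we have $\nu^\sharp(\alpha)=\alpha$, and so $Q(\alpha)\in[Q_1,Q(1)]$.
\end{proof}

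\section{Circles of two radii}\label{sec:two}

In this section $d=2$, $e(\theta)=(\cos\theta,\sin\theta)$ and $\Gamma=[0,\frac12]$. For $I\subset\Gamma$ put
\[H_I^tg(y)=\int_Ig(y+te(\theta))\,d\theta.\]

\begin{proposition}\label{prop:two}
Let $j\ge1$, $1\le t<t'\le2$ and $\ell=t'-t$. Let $g,g'\ge0$ have $L^1$ norms at most $1$ and $L^\infty$ norms at most $2^{2j}$. Then
\[\int_{\R^2}\min(H_\Gamma^tg,H_\Gamma^{t'}g')^{3/2}\,dy\lesssim j^{7/2}\ell^{-1/2}.\]
\end{proposition}

Circles of radii $t$ and $t'$ are internally tangent exactly when their centers are at distance $\ell$. The proposition is a continuous form of Erd\H os's bound $O(n^{3/2})$ for the number of unit distances among $n$ points \cite{Er}. Counting tangencies by means of rectangles is an idea from Wolff's work \cite{Wo}. With only two radii, the Cauchy--Schwarz inequality suffices for the count.

Let $\rho\le\frac12$ be a power of $2$ and let $s\le\ell\rho\le2s$. Split $\Gamma$ into dyadic intervals $\omega$ of length $\rho$, with centers $\theta_\omega$, and put $e_\omega=e(\theta_\omega)$. For each $\omega$, tile the plane by $s\rho\times s$ rectangles $R$ whose short side is parallel to $e_\omega$. Let $R^*$ be the concentric dilate of $R$ by a large absolute constant, and set
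\[R'=R^*+\ell e_\omega,\qquad a_R=\int_{R^*}g,\qquad b_R=\int_{R'}g'.\]
Sums over $R$ run over the tiles of all these tilings.

\begin{lemma}\label{lem:count}
$\sum_R\big(a_Rb_R\min(a_R,b_R)\big)^{1/2}\lesssim\log(1/\rho)$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the tiles with $b_R\le a_R$. For dyadic $\mu\le1$ let $\mathcal R$ be the family of such tiles with $\mu/2<a_R\le\mu$, and let $S=\sum_{R\in\mathcal R}b_R$. For each $\omega$ the sets $R'$ have bounded overlap, so $S\lesssim\rho^{-1}$. We shall show that $S\lesssim\mu^{-1/2}$. The lemma then follows, because $\sum_\mu\min(1,\mu^{1/2}\rho^{-1})\lesssim\log(1/\rho)$.

Write $g'(U)=\int_Ug'$. By the Cauchy--Schwarz inequality,
\[S^2=\Big(\int g'\sum_{R\in\mathcal R}\one_{R'}\Big)^2\le\sum_{R_1,R_2\in\mathcal R}g'(R_1'\cap R_2').\]
Let $\theta_i$ and $e_i$ be the angle and the direction attached to $R_i$. Call a pair \emph{far} if $|\theta_1-\theta_2|\ge C_1\rho$, where $C_1$ is a large constant. By bounded overlap, the other pairs contribute $O(S)$. Since $a_{R_1}a_{R_2}\ge\mu^2/4$, the far pairs contribute at most
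\begin{equation}\label{eq:far}
4\mu^{-2}\iint g(x_1)g(x_2)\sum_{\substack{(R_1,R_2)\text{ far}\\x_1\in R_1^*,\ x_2\in R_2^*}}g'(R_1'\cap R_2')\,dx_1dx_2.
\end{equation}

We claim that the inner sum has $O(1)$ nonzero terms. If $x_i\in R_i^*$ and $x'\in R_1'\cap R_2'$, then
\[x'-x_i=\ell e_i+O(s),\qquad|x'-x_i|^2=\ell^2+O(s^2).\]
For the second relation we used that the error in the direction $e_i$ is $O(s\rho)$. The first relation gives $x_2-x_1=\ell(e_1-e_2)+O(s)$. Thus $x_1,x_2$ determine $|\theta_1-\theta_2|$ up to $O(\rho)$, and $|x_2-x_1|\ge s$ if $C_1$ is large. The second relation gives
\[(x_2-x_1)\cdot(2x'-x_1-x_2)=O(s^2).\]
With $w=(x_2-x_1)/|x_2-x_1|$ it follows that $w\cdot(e_1+e_2)=O(\rho)$. Now $e_1+e_2$ is a multiple of $e(\frac{\theta_1+\theta_2}2)$ of length at least $1$, so $\theta_1+\theta_2$ is also determined up to $O(\rho)$. This leaves $O(1)$ choices for $(\theta_1,\theta_2)$, and for each of them $O(1)$ choices of tiles. The claim follows.

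Each term of the inner sum is at most $b_{R_1}\le\mu$, so \eqref{eq:far} is $O(\mu^{-1})$. Therefore $S^2\lesssim S+\mu^{-1}$, and $S\lesssim\mu^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two}]
Let $h=\min(H^t_\Gamma g,H^{t'}_\Gamma g')$. The set where $h\le1$ contributes at most $\int h\le1$.

\emph{Step 1: separating the angles.} For dyadic intervals $I,I'\subset\Gamma$ of equal length $s$, write $I\sim I'$ if $2s\le\dist(I,I')\le16s$. Fix $y$ with $h=h(y)>1$, and consider the functions $g(y+te(\theta))$ and $g'(y+t'e(\theta))$ on $\Gamma$. Let $\theta_0$ be the smaller of their medians. One function has integral at least $h/2$ to the left of $\theta_0$, and the other has integral at least $h/2$ to the right. Removing the set $|\theta-\theta_0|<2^{-2j-2}$ leaves at least $h/4$ on each side.

By pigeonholing there are dyadic $s_1,s_2\in[2^{-2j-2},\frac12]$ such that the two functions have integral $\gtrsim h/j$ on the portions $s_i\le|\theta-\theta_0|<2s_i$ of their respective sides. Cover both portions by dyadic intervals of length $s=\frac14\max(s_1,s_2)$. We obtain $I\sim I'$ with
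\[h\lesssim j\min\big(H^t_Ig(y),H^{t'}_{I'}g'(y)\big).\]
There are $O(j)$ values of $s$. It therefore suffices to show for each of them that
\begin{equation}\label{eq:fixeds}
\sum_{I\sim I',\ |I|=s}\int\min(H_I^tg,H_{I'}^{t'}g')^{3/2}\lesssim j\,\ell^{-1/2}.
\end{equation}

\emph{Step 2: a transversal estimate.} The map $(\theta,\theta')\mapsto t'e(\theta')-te(\theta)$ is at most two-to-one, because two distinct circles meet in at most two points. Its Jacobian $tt'|\sin(\theta-\theta')|$ is $\gtrsim s$ on $I\times I'$ whenever $I\sim I'$. Hence, for $\phi,\phi'\ge0$,
\[\sum_{I\sim I'}\int H_I^t\phi\;H_{I'}^{t'}\phi'\lesssim s^{-1}\|\phi\|_1\|\phi'\|_1.\]
We also have $\int H_I^t\phi=s\|\phi\|_1$, and likewise for $\phi'$. Now use $\min(u,v)^{3/2}\le(uv)^{1/2}\min(u,v)^{1/2}$ and the Cauchy--Schwarz inequality. For every dyadic $\omega\subset\Gamma$ with $|\omega|\ge s$ we get
\begin{equation}\label{eq:trans}
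\sum_{I\sim I',\ I\subset\omega}\int\min(H_I^t\phi,H_{I'}^{t'}\phi')^{3/2}\lesssim\Big(\frac{|\omega|}s\,\|\phi\|_1\|\phi'\|_1\min(\|\phi\|_1,\|\phi'\|_1)\Big)^{1/2}.
\end{equation}
If $s\ge\ell/4$, the choice $\omega=\Gamma$ gives \eqref{eq:fixeds}.

\emph{Step 3: small angles.} If $s<\ell/4$, choose a dyadic $\rho$ with $s\le\ell\rho<2s$, so that $s\le\rho<\frac12$, and use the tiles defined above. Let $I\subset\omega$ and $I'\sim I$, and let $\theta_I$ be the center of $I$. For $\theta\in I\cup I'$, both vectors
\[t\big(e(\theta)-e(\theta_I)\big),\qquad\ell\big(e(\theta)-e_\omega\big)\]
have length $O(s)$ and component $O(s\rho)$ along $e_\omega$. Given $y$, let $R$ be the tile for $\omega$ that contains $y+te(\theta_I)$. Then $y+te(\theta)\in R^*$ for $\theta\in I$, and $y+t'e(\theta')\in R'$ for $\theta'\in I'$. Consequently
\[\min(H_I^tg,H_{I'}^{t'}g')^{3/2}\le\sum_{R\text{ tile for }\omega}\min\big(H_I^t(g\one_{R^*}),H_{I'}^{t'}(g'\one_{R'})\big)^{3/2}.\]
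Apply \eqref{eq:trans} to each tile, noting that $\rho/s\sim\ell^{-1}$. Then Lemma \ref{lem:count} yields \eqref{eq:fixeds}, since $\rho\ge s\ge2^{-2j-4}$.
\end{proof}

\section{Upper bounds for general functions}\label{sec:upper}

Let $\psi\in C_c^\infty(\R^d)$ be radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $P_0=\psi(D)$, $P_j=\psi(2^{-j}D)-\psi(2^{1-j}D)$ and
\[M^jf=\sup_{t\in E}|A_tP_jf|.\]
The operator $M^0$ is dominated by convolution with a bounded integrable function, so it maps $L^p$ to $L^q$ for all $p\le q$.

Fix $j\ge1$ and $\delta=2^{-j}$. Let $\Theta$ be the set of $\tau\in\delta\Z$ for which $[\tau,\tau+\delta)$ meets $E$, and put
\[n(L)=\max_{u\in\R}\#\{\tau\in\Theta:|\tau-u|\le L\}.\]
By the definition of $\nu^\sharp$,
\begin{equation}\label{eq:n}
n(L)\lesssim_\eps L^\alpha\delta^{-\nu^\sharp(\alpha)-\eps}\qquad(L\ge\delta,\ \alpha\ge0).
\end{equation}

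\begin{proposition}\label{prop:key}
Let $F,X\subset\R^d$ have finite measure, $|f|\le\one_F$ and $L\ge2\delta$. Then
\begin{align}
\int_XM^jf&\lesssim|X|\min(1,|F|/\delta),\label{eq:triv}\\
\int_XM^jf&\lesssim\big(\delta^{d-1}n(L)|F||X|\big)^{1/2}+\delta^{-1/2}(\delta/L)^{\frac{d-1}4}|F|^{1/2}|X|.\label{eq:TT}
\end{align}
If $d=2$, then also
\begin{equation}\label{eq:new}
\int_XM^jf\lesssim j\big(\delta\,n(L)|F||X|\big)^{1/2}+j^{10/3}L^{-1/3}|F|^{1/3}|X|.
\end{equation}
\end{proposition}

\begin{proof}
The kernel $K_t$ of $A_tP_j$ satisfies $\|K_t\|_1\lesssim1$ and $\|K_t\|_\infty\lesssim\delta^{-1}$. This gives \eqref{eq:triv}.

For the other bounds we linearize. Choose measurable $t:X\to E$ and $\zeta:X\to\mathbb C$ with $|\zeta|=1$ and $M^jf(x)\le2\zeta(x)K_{t(x)}*f(x)$. Put
\[X_\tau=\{x\in X:\tau\le t(x)<\tau+\delta\},\qquad h_\tau(y)=\int_{X_\tau}\zeta(x)K_{t(x)}(x-y)\,dx.\]
Then $\int_XM^jf\le2\int_F|\sum_{\tau\in\Theta}h_\tau|$. Both $\widehat\sigma$ and $\nabla\widehat\sigma$ are $O(|\xi|^{-(d-1)/2})$. By Plancherel's theorem and the fundamental theorem of calculus in $t$, the operator $f\mapsto\sup_{\tau\le t<\tau+\delta}|K_t*f|$ has $L^2$ norm $O(\delta^{(d-1)/2})$. By duality,
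\begin{equation}\label{eq:L2}
\|h_\tau\|_2^2\lesssim\delta^{d-1}|X_\tau|.
\end{equation}

\emph{Proof of \eqref{eq:TT}.} This is the $TT^*$ argument of \cite{AHRS,BRRS}. The asymptotics of $\widehat\sigma$ and the dispersive estimate for the wave equation give
\[\Big|\int K_t(x-y)\overline{K_{t'}(x'-y)}\,dy\Big|\lesssim\delta^{-1}(\delta/|t-t'|)^{\frac{d-1}2}.\]
Expand $\|\sum h_\tau\|_2^2$. Use this bound when $|\tau-\tau'|>L$, and \eqref{eq:L2} otherwise. The result is
\[\Big\|\sum_\tau h_\tau\Big\|_2^2\lesssim\delta^{d-1}n(L)|X|+\delta^{-1}(\delta/L)^{\frac{d-1}2}|X|^2,\]
and \eqref{eq:TT} follows by the Cauchy--Schwarz inequality.

\emph{Proof of \eqref{eq:new}.} By a partition of unity and a rotation, we may replace $\sigma$ from the outset by $\chi\sigma$, where $\chi$ is smooth and supported in $e(\Gamma)$. The bound \eqref{eq:L2} is unaffected. With $\phi_\delta(x)=\delta^{-2}(1+|x|/\delta)^{-4}$ we now also have
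\begin{equation}\label{eq:pos}
|h_\tau|\lesssim H_\Gamma^\tau g_\tau,\qquad g_\tau=\phi_\delta*\one_{X_\tau},\qquad\|g_\tau\|_1+\delta^2\|g_\tau\|_\infty\lesssim|X_\tau|.
\end{equation}

Split $\Theta$ into $j+1$ classes. For $0\le i<j$ the $i$th class is given by $2^{-i-1}|X|<|X_\tau|\le2^{-i}|X|$, and the last class by $|X_\tau|\le\delta|X|$. Fix a class $\Theta'$ and let $T=\#\Theta'$. There is a number $m$ with $|X_\tau|\le m$ on $\Theta'$ and $mT\le2|X|$. Put $n=n(L)$ and
\[G=\sum_{\substack{\tau,\tau'\in\Theta'\\|\tau-\tau'|>L}}\min(|h_\tau|,|h_{\tau'}|)^{3/2}.\]

At a given point, arrange the numbers $|h_\tau|$, $\tau\in\Theta'$, as $c_1\ge c_2\ge\cdots$. If $k>2n$, then each of the first $k$ times is at distance greater than $L$ from at least $k/2$ of them. Hence $G\ge\frac12k^2c_k^{3/2}$, and so $c_k\lesssim k^{-4/3}G^{2/3}$. Treating the terms $k\le2n$ by the Cauchy--Schwarz inequality, we obtain
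\begin{equation}\label{eq:ptw}
\sum_{\tau\in\Theta'}|h_\tau|\lesssim n^{1/2}\Big(\sum_{\tau\in\Theta'}|h_\tau|^2\Big)^{1/2}+n^{-1/3}G^{2/3}.
\end{equation}
By \eqref{eq:L2}, the integral of the first term over $F$ is $O((\delta n|F||X|)^{1/2})$.

For $r\ge L$ there are $O(nr/L)$ times within distance $r$ of a given $\tau$. So among the $\tau'$ with $|\tau-\tau'|>L$, the $k$th closest is at distance $\gtrsim kL/n$. By \eqref{eq:pos} and Proposition \ref{prop:two},
\[\int G\lesssim j^{7/2}m^{3/2}\,T\sum_{k=1}^T\Big(\frac n{kL}\Big)^{1/2}\lesssim j^{7/2}\Big(\frac nL\Big)^{1/2}|X|^{3/2}.\]
By H\"older's inequality, the integral over $F$ of the last term in \eqref{eq:ptw} is therefore $O(j^{7/3}L^{-1/3}|F|^{1/3}|X|)$. Summing over the classes gives \eqref{eq:new}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $\overline{\T_E}$ is convex. It contains $Q_1$ and, by \cite{SWW1}, also $Q_2$. In view of Lemmas \ref{lem:nec} and \ref{lem:hull}, it remains to show that $Q(\alpha)\in\overline{\T_E}$ for $0\le\alpha\le1$. Write $(\frac1p,\frac1q)=Q(\alpha)$ and $\nu=\nu^\sharp(\alpha)\le1$. We claim that for $|f|\le\one_F$,
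\begin{equation}\label{eq:rwt}
\int_XM^jf\lesssim_\eps\delta^{-\eps}|F|^{1/p}|X|^{1-1/q}.
\end{equation}
Let $\eta=|X|^{-1}\int_XM^jf$, which we may assume positive. By \eqref{eq:triv}, $\eta\lesssim1$ and $\delta\lesssim|F|/\eta$. Below, the value of $\eps$ may change from line to line.

If $d=2$, take $L=Cj^{10}|F|\eta^{-3}$. For large $C$ we have $L\ge2\delta$, and the last term of \eqref{eq:new} is absorbed by the left-hand side. By \eqref{eq:n},
\[\eta^2|X|\lesssim\delta^{-\eps}\delta^{1-\nu}|F|\,(|F|\eta^{-3})^\alpha\lesssim\delta^{-\eps}|F|^{2+\alpha-\nu}\eta^{-(1+3\alpha-\nu)}.\]
That is, $\eta^q|X|\lesssim\delta^{-\eps}|F|^{q/p}$, which is \eqref{eq:rwt}.

If $d\ge3$, take $L=C\delta(|F|\delta^{-1}\eta^{-2})^{2/(d-1)}$ in \eqref{eq:TT}. With $a=\frac{2\alpha}{d-1}$ and $b=d-1-\nu+\alpha-a\ge0$, the same reasoning gives
\[\eta^2|X|\lesssim\delta^{-\eps}\delta^b|F|(|F|\eta^{-2})^a\lesssim\delta^{-\eps}|F|^{1+a+b}\eta^{-2a-b}.\]
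This is again \eqref{eq:rwt}, since $q=2+2a+b$ and $q/p=1+a+b$.

Letting $L\to\infty$ in \eqref{eq:TT} shows that $\int_XM^jf\lesssim_\eps\delta^{\frac{d-1-\beta}2-\eps}|F|^{1/2}|X|^{1/2}$. Suppose that $\beta<d-1$. Weighted geometric means of this bound and \eqref{eq:rwt} are then summable in $j$. So $M_E$ is of restricted weak type on the open segment from $Q(\alpha)$ to $(\frac12,\frac12)$. Real interpolation with the $L^\infty$ bound gives strong type at points arbitrarily close to $Q(\alpha)$.

The only case left is $d=2$, $\beta=1$. Then $Q(\alpha)$ lies on the segment from $(\frac12,\frac12)$ to $(\frac25,\frac15)$. This segment is contained in $\overline{\T_{[1,2]}}$ by Schlag's theorem \cite{Sch}.
\end{proof}

\section{Radial functions in the plane}\label{sec:radial}

By the remarks following Theorem \ref{thm:radial}, we may assume $p\le2$. Let $f(x)=f_0(|x|)\ge0$, $r=|x|$, $a=|r-t|$ and $b=r+t$. The substitution $s=|x-t\omega|$ gives
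\begin{align}
A_tf(x)&=\frac2\pi\int_a^b\frac{sf_0(s)\,ds}{\sqrt{(b^2-s^2)(s^2-a^2)}}\notag\\
&\sim r^{-1/2}\int_a^b\big[(s-a)^{-1/2}+(b-s)^{-1/2}\big]s^{1/2}f_0(s)\,ds,\label{eq:polar}
\end{align}
because $b(b-a)\sim r$. Since $E_{2\delta}$ is the union of two translates of $E_\delta$, doubling either argument changes $\Phi_q$ by at most a constant factor. We use this without further comment.

\subsection{Necessity}
The indicator $f$ of the disc $|x|\le2\delta$ satisfies $M_Ef(x)\gtrsim\delta$ for $|x|\in E_\delta$. This gives the first condition in (ii).

Next let $q>2$, $\delta\le\rho\le\frac18$ and $s_0\in[\frac12,3]$. Put
\[f_0(s)=(\delta+|s-s_0|)^{-1/2}\one_{\{|s-s_0|\le2\rho\}}.\]
Suppose that $u\in E_\delta$ and $r=|u-s_0|\ge\rho$, and choose $t\in E$ with $|t-u|\le\delta$. One of $a,b$ is within $\delta$ of $s_0$, and $b-a\ge2\rho$. By \eqref{eq:polar}, $M_Ef\gtrsim r^{-1/2}\log\frac{2\rho}\delta$ at radius $r$. So boundedness implies
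\[\int_{E_\delta\cap\{|u-s_0|\ge\rho\}}|u-s_0|^{1-\frac q2}\,du\lesssim\|f\|_p^q\,(\log\tfrac{2\rho}\delta)^{-q}.\]
The supremum defining $\Phi_q$ may be restricted to $s\in[\frac34,\frac94]$. Taking $s_0=s$ and $s_0=s+2\rho$, we see that $\Phi_q(\delta,\rho)$ obeys the same bound. For $p=2$ we have $\|f\|_2^2\sim\log\frac{2\rho}\delta$, which gives (iii). For $p<2$ and $\rho=\delta$ we have $\|f\|_p\sim\delta^{\frac1p-\frac12}$, which gives the second condition in (ii).

For (iv), translate $K$ into $[1,\infty)$ and let $\phi\ge1$ on $K$. The Fourier transform of $u^{-1/2}e^{-u}\one_{u>0}$ has modulus $\sqrt\pi(1+\xi^2)^{-1/4}$. Hence
\[\phi(a)=\int_0^\infty u^{-1/2}e^{-u}\gamma(a+u)\,du\quad\text{with}\quad\|\gamma\|_2\sim\|\phi\|_{H^{1/2}}.\]
Put $g=\sum_{n\ge0}e^{-n}|\gamma(\cdot+n)|$ and $f_0(s)=s^{-1/2}g(s)$. Then $\int_0^1u^{-1/2}g(a+u)\,du\ge1$ for $a\in K$. By \eqref{eq:polar}, $M_Ef\gtrsim r^{-1/2}$ for $r\in K+E$. Thus $|K+E|\lesssim\|f\|_2^2\lesssim\|\phi\|_{H^{1/2}}^2$.

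\subsection{A summation lemma}
Let $Y,Z$ be $\sigma$-finite measure spaces and $S\subset Y\times Z$. Suppose that the \emph{rows} $\{z:(y,z)\in S\}$ have measure at most $A$, and the \emph{columns} $\{y:(y,z)\in S\}$ have measure at most $B$. By the inequalities of H\"older and Minkowski, the operator $T_S$ with kernel $\one_S$ satisfies
\begin{equation}\label{eq:young}
\|T_S\|_{L^p(Z)\to L^q(Y)}\le A^{1/p'}B^{1/q},\qquad1\le p\le q.
\end{equation}
The next lemma is a form of Adams's trace theorem \cite[\S7.2]{AH}. The proof uses Bourgain's summation argument \cite{Bo85}.

\begin{lemma}\label{lem:sum}
Let $1<p<q<\infty$ and $\kappa\ne0$. For $i\in\Z$, let $S_i$ have rows of measure $O(2^i)$ and columns of measure $O(2^{i\kappa})$. Then $T=\sum_i2^{-i(\frac1{p'}+\frac\kappa q)}T_{S_i}$ is bounded from $L^p$ to $L^q$.
\end{lemma}

\begin{proof}
Let $(p_1,q_1)$ be close to $(p,q)$, with $\frac1{p_1'}+\frac\kappa{q_1}=\frac1{p'}+\frac\kappa q$. Apply \eqref{eq:young} with $\frac1q$ replaced by $\frac1{q_1}$ and $\frac1p$ by $\frac1{p_1}\pm\eps$. This gives
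\[\|T\one_F\|_{q_1}\lesssim|F|^{1/p_1}\sum_i\min_\pm(2^{-i}|F|)^{\pm\eps}\lesssim|F|^{1/p_1}.\]
Since $\kappa\ne0$, both $p_1$ and $q_1$ vary, and the Marcinkiewicz theorem applies.
\end{proof}

\subsection{Sufficiency}
Let $g(s)=s^{1/p}f_0(s)\one_{s>0}$, so that $\|g\|_p\sim\|f\|_p$, and fix a measurable choice $t=t(r)\in E$. For a fixed choice of signs put $c(r)=\pm r\pm t(r)$, and define
\begin{align*}
Ug(r)&=\int_{|s-c(r)|\le4\min(r,1)}|s-c(r)|^{-1/2}g(s)\,ds,\\
Vg(r)&=\one_{\{a<1/4\}}\int_a^{1/4}s^{\frac12-\frac1p}(s-a)^{-1/2}g(s)\,ds.
\end{align*}
Let $d\mu=\min(r,1)^{1-\frac q2}\,dr$ on $(0,\infty)$. On the part $s\ge\frac14$ of the integral in \eqref{eq:polar} we have $s\sim1+r$. The part $s<\frac14$ occurs only if $r\sim1$, and there $b-s\ge1$. As $p\le q$, it suffices to prove
\[\|Ug\|_{L^q(\mu)}\lesssim\|g\|_p,\qquad\|Vg\|_{L^q(dr)}\lesssim\|g\|_p.\]
For $p=2$ the factor $s^{\frac12-\frac1p}$ is absent, and only $U$ is needed.

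If $|c(r)-s|\le\delta$, then $r=|u\pm s|$ for some $u\in E_\delta$. So for $\delta\lesssim\rho\lesssim1$ and all $s$,
\begin{equation}\label{eq:col}
\mu\{r\ge\rho:|c(r)-s|\le\delta\}\lesssim\begin{cases}|E_\delta|&\text{if }q\le2,\\\Phi_q(\delta,\rho)&\text{if }q>2.\end{cases}
\end{equation}

\emph{The operator $V$ for $p<2$.} The hypothesis gives $|E|=0$, so $a(r)>0$ almost everywhere. Let $V_{k,l}$ be the part of $V$ where $a\sim2^{-k}$ and $s-a\sim2^{l-k}$, so that $s\sim2^{\max(l,0)-k}$. The support of its kernel has rows of measure $O(2^{l-k})$. Its columns have measure $O(|E_\delta|)$ with $\delta=2^{\min(l,0)-k}$. Indeed, $r\in\pm s+E_{C\delta}$ if $l\le0$, and $r\in E_{C\delta}$ if $l>0$. By \eqref{eq:young} and the first condition in (ii),
\[\|V_{k,l}\|_{p\to q}\lesssim2^{(\max(l,0)+l-2k)(\frac12-\frac1p)}\,2^{(\min(l,0)-k)(\frac2p-1)}\le2^{-|l|(\frac1p-\frac12)}.\]
For fixed $l$, both the $r$-supports and the $s$-supports have bounded overlap in $k$. Since $p\le q$, the sum over $k$ obeys the same bound, and we can then sum in $l$.

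\emph{The operator $U$ for $p<2$.} We have $Ug\lesssim\sum_{i\le3}2^{-i/2}T_{S_i}g$, where
\[S_i=\{(r,s):|s-c(r)|\le2^i\le8\min(r,1)\}.\]
If $q\le2$, the columns have measure $O(2^{iq(\frac2p-1)})$ by \eqref{eq:col}. By \eqref{eq:young} the $i$th term has norm $O(2^{i(\frac1p-\frac12)})$, which is summable. If $q>2$, then $1<p<q$ and the columns have measure $O(2^{i\kappa})$ with $\kappa=q(\frac1p-\frac12)$. As $\frac1{p'}+\frac\kappa q=\frac12$, Lemma \ref{lem:sum} applies.

\emph{The case $p=2<q$.} By the one-third trick, there are two dyadic grids such that each interval lies in a member of one of them that is at most six times as long. It therefore suffices to bound, for a single grid,
\[\sum_{k\ge0}|I_k|^{-1/2}\int_{I_k}g.\]
Here $I_0(r)\supset I_1(r)\supset\cdots$ are the consecutive intervals of the grid that contain $c(r)$, starting from $|I_0(r)|\sim\min(r,1)$. Let $d_I$ be the modulus of the Haar coefficient of $g$ on $I$, so that $\|d\|_{\ell^2}\le\|g\|_2$. The averages of $g$ over $I$ and over either child of $I$ differ by $|I|^{-1/2}d_I$. Telescoping, we bound the sum by a multiple of
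\begin{equation}\label{eq:haar}
|I_0|^{-1/2}\int_{I_0}g+\sum_{k\ge0}d_{I_k}.
\end{equation}
By \eqref{eq:col} and (iii), every $I$ satisfies
\[\mu\{r:I=I_m(r)\text{ for some }m\ge k\}\lesssim(1+k)^{-q/2}.\]
So the sets $S_i=\{(r,I_k(r)):2^i\le k+1<2^{i+1}\}$, $i\ge0$, have rows of cardinality $2^i$ and columns of measure $O(2^{-iq/2})$. Lemma \ref{lem:sum} with $\kappa=-q/2$ bounds the second term of \eqref{eq:haar} in $L^q(\mu)$ by $C\|d\|_{\ell^2}$.

The first term has norm at most a multiple of the $\ell^q$ norm of $(|I|^{-1/2}\int_Ig)_I$. If $I^{(k)}$ denotes the $k$th ancestor of $I$, then $|I|^{-1/2}\int_Ig\le\sum_{k\ge1}2^{-k/2}d_{I^{(k)}}$. That $\ell^q$ norm is thus at most $\sum_k2^{-k(\frac12-\frac1q)}\|d\|_{\ell^q}\lesssim\|g\|_2$.

\emph{The case $p=q=2$.} We may take $g$ continuous with compact support. Let $\mathcal G$ be the Bessel kernel of order $\frac12$ on $\R$, so that $Ug(r)\lesssim\mathcal G*g(c(r))$. Put $K_\lambda=\{\mathcal G*g\ge\lambda\}$. Capacity is invariant under reflection, so (iv) gives
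\[|\{r:c(r)\in K_\lambda\}|\le|K_\lambda\pm E|\lesssim\capa(K_\lambda).\]
The capacitary strong type inequality \cite[Theorem 7.1.1]{AH} states that
\[\int_0^\infty\capa(K_\lambda)\,\lambda\,d\lambda\lesssim\|g\|_2^2.\]
Hence $\|Ug\|_2\lesssim\|g\|_2$. This completes the proof of Theorem \ref{thm:radial}.\qed

\begin{remarka}
Setting $q=2$ in (iii) gives the condition $\sup_\delta|E_\delta|\log\frac2\delta<\infty$. This is \emph{not} sufficient for boundedness on $L^2_\rad(\R^2)$. Let $E-1$ consist of the sums $\sum_{n\ge1}\epsilon_n2^{-n}$, $\epsilon_n\in\{0,1\}$, in which $\epsilon_n=0$ whenever $n$ is a power of $2$. Let $K$ consist of those in which $\epsilon_n=0$ for all other $n$. Then $|E_\delta|\lesssim1/\log\frac2\delta$ and $K+E=[1,2]$. But $K$ has finite Hausdorff measure for the gauge $1/\log\frac1r$, so $\capa(K)=0$ by \cite[Theorem 5.1.9]{AH}.
\end{remarka}

\section{A counterexample to fractal local smoothing}\label{sec:counter}

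The example uses the Talbot effect, in the spirit of Bourgain's construction for the Schr\"odinger maximal function \cite{Bo16}. We send several wave packets through one region and arrange that they interfere constructively at many times of $E$.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Here $\alpha=(d-1)(\frac p2-1)\in(0,1)$. Fix an integer $A\ge\frac{2\alpha}{1-\alpha}$, and then an integer $B$ that is large in terms of $A$ and $\alpha$. Put $\nu=1-\frac{3-\alpha}B>\alpha$. For large dyadic $K$ let
\[\lambda=K^B,\qquad T=K^{-A-1},\qquad W=K^{-A-3},\qquad t_K=1+K^{-1},\]
and define
\[E^K=\{t_K+mT+l/\lambda:\ m,l\in\Z,\ 0\le m<K^A,\ 0\le l<W\lambda\},\qquad E=\{1\}\cup\bigcup_KE^K.\]
Thus $E^K\subset[1+K^{-1},1+2K^{-1}]$ and $\#E^K=K^{B-3}$.

\emph{Step 1: $\nu^\sharp(\alpha)\le\nu$.} We claim that $N(E^K\cap J,\delta)\lesssim|J|^\alpha\delta^{-\nu}$ for $|J|\ge\delta$, uniformly in $K$. If $\delta\ge T$, the left side is
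\[\lesssim1+\delta^{-1}\min(|J|,K^{-1})\le1+\delta^{-1}|J|^\alpha K^{\alpha-1},\]
and $K^{\alpha-1}\le T^{1-\nu}\le\delta^{1-\nu}$ for large $B$.

If $\lambda^{-1}\le\delta\le W$, the left side is $O(\delta^{-1}\min(|J|,W))$ for $|J|\le T$, and $O(\delta^{-1}K^{-2}\min(|J|,K^{-1}))$ for $|J|\ge T$. Our choice of $A$ gives $W^{1-\alpha}\le K^{\alpha-3}$, so both bounds are $O(\delta^{-1}|J|^\alpha K^{\alpha-3})$. Moreover $K^{\alpha-3}=\lambda^{\nu-1}\le\delta^{1-\nu}$.

For $W\le\delta\le T$ and for $\delta\le\lambda^{-1}$, the covering number is comparable to its value at the right endpoint of the range. This proves the claim. The sets $E^K$ with $K\ge1/\delta$ all lie in $[1,1+2\delta]$, and there are $O(\log\frac1\delta)$ others. Hence $\nu^\sharp(\alpha)\le\nu$.

\emph{Step 2: the wave packets.} Let $V=(4\pi/(\lambda T))^{1/2}$ and $\mathsf D=\operatorname{diag}(W,V,\dots,V)$. For large $B$ we have $\lambda^{-1}\ll V\ll W$ and $K^3V^2\ll W$. For $k\in\{1,\dots,K\}^{d-1}$ put
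\[\xi_k=\big(\lambda-\pi|k|^2/T,\ \lambda Vk\big),\qquad\omega_k=\xi_k/|\xi_k|.\]
Then $|\xi_k|=\lambda+\pi|k|^2/T$, and $\mathsf D^{-1}(\omega_k-e_1)=(0,k)+o(1)$ as $K\to\infty$.

Fix a real Schwartz function $\phi$ with $\widehat\phi\in C_c^\infty$ and $\phi\ge1$ on $\{|x|\le6d\}$. Let $u_k(\cdot,\tau)$ be the result of applying $e^{i\tau\sqrt{-\Delta}}$ to $e^{i\xi_k\cdot x}\phi(\mathsf D^{-1}x)$. Then
\[u_k(x,\tau)=e^{i(x\cdot\xi_k+\tau|\xi_k|)}\phi_{k,\tau}\big(\mathsf D^{-1}(x+\tau\omega_k)\big),\qquad\widehat{\phi_{k,\tau}}=\widehat\phi\,e^{i\tau R_k},\]
where $R_k(\zeta)=|\xi_k+\mathsf D^{-1}\zeta|-|\xi_k|-\omega_k\cdot\mathsf D^{-1}\zeta$. On the support of $\widehat\phi$, the function $R_k$ and its derivatives are $O(\lambda^{-1}V^{-2})=O(T)$. So $\phi_{k,\tau}=\phi+O(T)$ in the Schwartz topology, uniformly for $|\tau|\le2$.

Let $f=\sum_ku_k(\cdot,-t_K)$. The rescaled centers $\mathsf D^{-1}t_K\omega_k$ are $\frac12$-separated. Hence $\|f\|_\infty\lesssim1$, and
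\[\|f\|_p^p\lesssim\|f\|_1\lesssim K^{d-1}\det\mathsf D.\]

\emph{Step 3: interference.} Let $t\in E^K$ and $\tau=t-t_K=mT+l/\lambda\le K^{-1}$. Modulo $2\pi$,
\[x\cdot\xi_k+\tau|\xi_k|\equiv\lambda(x_1+\tau)+\frac{\pi|k|^2}T\Big(\frac{2l}\lambda-x_1-\tau\Big)+\lambda Vk\cdot x'.\]
For a small $c>0$ consider the set where
\[|x_1+\tau-2l/\lambda|\le cW,\qquad|x'|\le V,\qquad\dist(\lambda Vx',2\pi\Z^{d-1})\le c/K.\]
Since $\lambda V^2=4\pi/T$ is large, this set has measure $\gtrsim K^{1-d}\det\mathsf D$. Since $K^2W=T$, all the phases agree on it up to $O(c)$. Also $|\mathsf D^{-1}(x+\tau\omega_k)|\le6d$ there. Thus $|e^{it\sqrt{-\Delta}}f|\gtrsim K^{d-1}$ on this set, and
\[\|e^{it\sqrt{-\Delta}}f\|_p^p\gtrsim K^{(d-1)(p-2)}\|f\|_p^p=K^{2\alpha}\|f\|_p^p.\]

Let $2^j=\lambda$. The Fourier support of $f$ lies in $\{|\xi|=\lambda(1+o(1))\}$, so $f=P_j\tilde f$ with $\|\tilde f\|_p\lesssim\|f\|_p$. The set $E^K$ is $2^{-j}$-separated, so it extends to a set $\mathcal E_j$. Therefore
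\[\sum_{t\in\mathcal E_j}\|e^{it\sqrt{-\Delta}}P_j\tilde f\|_p^p\gtrsim K^{B-3+2\alpha}\|\tilde f\|_p^p=2^{j(\nu+\frac\alpha B)}\|\tilde f\|_p^p.\]
By Step 1, this contradicts \eqref{eq:LS} for $\eps<\alpha/B$.
\end{proof}

\end{document}
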